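# Noninner automorphisms of order $p$ centralizing the centre and the Frattini quotient

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all finite nonabelian $p$-groups $G$ that have a noninner automorphism of order $p$ acting trivially on both $Z(G)$ and $G/\Phi(G)$. Such an automorphism exists unless $\Phi(G)$ is cyclic and central, or $G$ belongs to one explicit family of $2$-groups. We deduce the conjecture of Abdollahi, Ghoraishi, Guerboussa, Reguiat and Wilkens that every finite nonabelian $p$-group has a noninner automorphism of order $p$ fixing its centre elementwise. We also show, for every prime, that the centre cannot be replaced by the Frattini subgroup.

## 1. Introduction

All groups are finite. An automorphism $\alpha$ of $G$ is *quadratic* if $[G,\alpha,\alpha]=1$, and *cubic* if $[G,\alpha,\alpha,\alpha]=1$.

### Previous results

Let $G$ be a nonabelian $p$-group. Berkovich asked whether $G$ has a noninner automorphism of order $p$. Abdollahi [1, Theorem 2.6] proved this when $G/Z(G)$ is powerful. His automorphism fixes $\Phi(G)$ elementwise if $p$ is odd, and fixes $\Phi(G)$ or $\Omega_1(Z(G))$ elementwise if $p=2$.

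In November 2026, Kızmaz [10] answered Berkovich's question affirmatively for all $G$. His automorphism is cubic, and it is quadratic if $p$ is odd or $Z(G)$ is noncyclic. For odd $p$ it fixes $\Omega_1(Z(G))$. His main theorems do not control the action on the whole centre or on $G/\Phi(G)$.

For automorphisms of $p$-*power* order, such control is classical. Gaschütz [7] proved that noninner ones exist, and Schmid [12] showed that they can be chosen to centralize $Z(G)$. Müller [11] showed that they can be chosen to centralize $G/\Phi(G)$ as well, unless $\Phi(G)$ is cyclic and central.

The order $p$ version of Schmid's theorem is Conjecture 1.1 of Abdollahi, Ghoraishi, Guerboussa, Reguiat and Wilkens [3]. It was known in special cases, including regular groups, groups of class 2, groups of coclass 2, and groups with powerful central quotient; see [3].

### New results

We prove the order $p$ version of Müller's theorem. It has exactly one additional family of exceptions. For $n\ge4$, writing $v=[x,y]$, let
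$$H_n=\langle x,y\mid x^{2^n}=y^2=v^2=[v,y]=[x^4,y]=1,\ [v,x]=x^{2^{n-1}}\rangle .$$
This group has order $2^{n+2}$.

**Theorem A.** *A nonabelian $p$-group $G$ has a noninner automorphism of order $p$ centralizing both $Z(G)$ and $G/\Phi(G)$ if and only if neither of the following holds.*

* **(E1)** *$\Phi(G)$ is cyclic and central.*
* **(E2)** *$p=2$ and $G=HC_G(H)$, where $H\cong H_n$ for some $n\ge 4$ and $\Phi(G)=\Phi(H)$.*

*When it exists, the automorphism can be chosen cubic. It can be chosen quadratic if $p$ is odd or $Z(G)\cap\Phi(G)$ is noncyclic.*

The first corollary proves the conjecture of [3]. It also strengthens Theorems A and B of [10], keeping their commutator conditions.

**Corollary B.** *Every nonabelian $p$-group $G$ has a noninner automorphism of order $p$ fixing $Z(G)$ elementwise. It can be chosen cubic, and quadratic if $p$ is odd or $Z(G)$ is noncyclic.*

**Corollary C.** *A nonabelian $p$-group $G$ has no noninner automorphism of order $p$ centralizing $G/\Phi(G)$ if and only if either $G$ is extraspecial, or $p$ is odd and $Z(G)=\Phi(G)$ is cyclic.*

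Thus the conclusion about the centre in Abdollahi's theorem extends, in a stronger form, to all nonabelian $p$-groups. The conclusion about $\Phi(G)$ does not extend, for any prime.

**Theorem D.** *For every noncyclic $p$-group $P$ there is a $p$-group $G$ with a normal subgroup $N\le\Phi(G)$ such that $G/N\cong P$ and $C_G(N)=Z(N)$ is the regular module $\mathbb F_pP$. Every automorphism of $G$ fixing $N$ elementwise is inner.*

Schmid [13] conjectured that $Z(\Phi(G))$ is never cohomologically trivial over $G/\Phi(G)$; see also [1, Conjecture 1.1]. Taking $P=C_p^d$ gives counterexamples for every $p$ and every number of generators $d\ge2$. The only earlier counterexamples I know are Abdollahi's two-generator groups of order $2^8$; see [2, 5].

### Method

Several tools come from Kızmaz [10]: the cohomological lemmas of Section 2, the lifting of a transvection and its control through a normal subgroup of order $p^2$, and the idea of correcting a lift by a derivation of order four. The reduction in Section 4 follows the ideas of [6], [1, Lemma 2.2] and [8].

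The new work is to carry out the construction inside $\Phi(G)$ and modulo the whole centre. The elementary abelian normal subgroup we use then need not be maximal in $G$. This produces a further configuration, case (III) in Section 5, from which the groups $H_n$ arise. The proofs below rely only on textbook results.

## 2. Preliminaries

We write $[g,h]=g^{-1}h^{-1}gh$ and use right modules. Elementary abelian normal subgroups are written additively when convenient, so that $[u,g]=u(g-1)$. A derivation satisfies $\delta(gh)=\delta(g)h+\delta(h)$. Its restriction to a normal subgroup that acts trivially is an equivariant homomorphism.

Let $D$ be an abelian normal subgroup of a $p$-group $G$, and let $\delta:G\to D$ be a derivation. Then $\alpha_\delta(g)=g\delta(g)$ is an endomorphism, and
$$\alpha_\delta^2(g)=g\,\delta(g)^2\,\delta(\delta(g)).\tag{2.1}$$
If $D\le Z(G)\Phi(G)$ and $\delta$ vanishes on $Z(G)$, then $\alpha_\delta$ is an automorphism, because its image contains $Z(G)$ and supplements $Z(G)\Phi(G)$. If moreover $D$ is elementary abelian and $\delta\circ\delta=0$, then $\alpha_\delta$ is quadratic and $\alpha_\delta^p=1$.

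We use three standard facts about a $p$-group $L$.

* An $\mathbb F_pL$-module $M$ with $H^1(L,M)=0$ is free [4, VI.8].
* If $L$ is noncyclic and has no normal subgroup $C_p\times C_p$, then $p=2$ and $L$ is of maximal class, that is, nonabelian dihedral, semidihedral or generalized quaternion [9, Theorem 5.4.10].
* A nonabelian $2$-group $L$ is of maximal class if and only if $|L:L'|=4$. In that case $Z(L)$ has order 2 and lies in $L'$ [9, Section 5.4].

For a finite $\mathbb F_pL$-module $M$, put
$$b_L(M)=\dim\operatorname{Der}(L,M)-\dim M=\dim H^1(L,M)-\dim M^L .$$
The next three lemmas are, in substance, in [10, Sections 2–4].

**Lemma 2.1.** *If $H\le L$, then $b_H(M)\le |L:H|\,b_L(M)$. If equality holds, then restriction $H^2(L,M)\to H^2(H,M)$ is injective and corestriction $H^1(H,M)\to H^1(L,M)$ is surjective.*

*Proof.* For an exact sequence $0\to T'\to T\to T''\to0$, the long exact sequence gives
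$$b_L(T)=b_L(T')+b_L(T'')-\operatorname{rank}\partial,$$
where $\partial:H^1(L,T'')\to H^2(L,T')$ is the connecting map.

Take $T=M\otimes\mathbb F_p[H\backslash L]$ and $m=|L:H|$. By Shapiro's lemma, $b_L(T)=b_H(M)$. All composition factors of the permutation module are trivial, so $T$ has a filtration with $m$ factors isomorphic to $M$. This proves the inequality.

The natural maps $M\to T$ and $T\to M$ induce restriction and corestriction. The cokernel of the first and the kernel of the second each have a filtration with $m-1$ factors $M$. Equality therefore forces $\partial=0$ in both of the corresponding sequences. ∎

**Lemma 2.2.** *Suppose that $L$ is noncyclic, $M\ne0$, $b_L(M)\le0$ and $S=C_L(M)\ne1$. Then $S$ is cyclic and $b_L(M)=0$. If $U$ is the subgroup of order $p$ in $S$, then:*

1. *restriction $H^2(L,M)\to H^2(U,M)$ is injective;*
2. *every derivation $L\to M$ takes its values in $[M,L]$;*
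3. *$M$ is free over every subgroup of order $p$ of $L$ other than $U$.*

*Proof.* Let $d(S)$ be the minimal number of generators of $S$. Then
$$0\le(d(S)-1)\dim M=b_S(M)\le|L:S|\,b_L(M)\le0 .$$
So $S$ is cyclic and $b_L(M)=0=b_U(M)$. Also $U\le Z(L)$. Lemma 2.1 gives (1).

By the same lemma, every class in $H^1(L,M)$ is a corestriction from $U$. Its image in $\operatorname{Hom}(L,M/[M,L])$ therefore factors through the transfer $L\to U$, which is $g\mapsto g^{|L:U|}$. This map is trivial because $L$ is noncyclic. That proves (2).

Let $x\notin U$ have order $p$. A derivation on $U\times\langle x\rangle$ consists of a derivation on $\langle x\rangle$ and a homomorphism $U\to C_M(x)$. Hence
$$\dim H^1(\langle x\rangle,M)=b_{U\times\langle x\rangle}(M)\le0,$$
which proves (3). ∎

**Lemma 2.3.** *Let $N\le J\le G$, where $N$ is an abelian normal subgroup of $G$ acting trivially on the $G$-module $M$. Suppose that restriction $H^2(G/N,M)\to H^2(J/N,M)$ is injective. If a $G$-homomorphism $s:N\to M$ extends to a derivation on $J$, then it extends to a derivation on $G$.*

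*Proof.* By the five-term exact sequence, the obstruction to extending $s$ to $G$ is its transgression in $H^2(G/N,M)$. This restricts to the obstruction for $J$, which is zero. ∎

## 3. The exceptional groups

Call an automorphism of $G$ *admissible* if it centralizes $Z(G)$ and $G/\Phi(G)$.

**Lemma 3.1.** *Let $D$ be a $p$-group, and let $R$ be a cyclic central subgroup containing $\Phi(D)$. Every automorphism centralizing $Z(D)$ and $D/R$ is inner.*

*Proof.* Such an automorphism is determined by a homomorphism $D/Z(D)\to R$. Since $D/Z(D)$ is elementary abelian, there are at most $|D:Z(D)|$ of these. The inner automorphisms already account for that many. ∎

To construct $H_n$, let an element $x$ of order $2^n$ act on $\langle y,v,z\rangle\cong C_2^3$ by
$$y^x=yv,\qquad v^x=vz,\qquad z^x=z .$$
In the semidirect product, identify the central involutions $z$ and $x^{2^{n-1}}$. The resulting group has order $2^{n+2}$ and satisfies the relations of $H_n$. Those relations allow order at most $2^{n+2}$, as one sees by factoring out $\langle x^4\rangle$ and then $\langle v\rangle$. From this model,
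$$Z(H_n)=\langle x^4\rangle,\quad H_n'=\langle v,z\rangle,\quad \Phi(H_n)=\langle x^2\rangle\times\langle v\rangle,\quad [\Phi(H_n),H_n]=\langle z\rangle .$$

**Proposition 3.2.** *If $G$ satisfies (E1) or (E2), then every admissible automorphism $\alpha$ of order $p$ is inner.*

*Proof.* For (E1), apply Lemma 3.1.

Assume (E2), and put $D=C_G(H)$. Then $Z(D)=Z(G)$ and $\Phi(D)\le D\cap H=Z(H)$. Since $\Phi(G)\le H$, the automorphism $\alpha$ preserves $H$, and hence also $D$. Moreover $[D,\alpha]\le Z(H)$. By Lemma 3.1, $\alpha|_D$ is inner. It remains to show that $\alpha|_H$ is inner.

Write $\alpha(x)=xa$ and $\alpha(y)=yb$ with $a,b\in\Phi(H)$. Then
$$x^4=(xa)^4=x^4a^4,\qquad 1=(yb)^2=b^2[b,y].$$
Thus $a^4=b^4=1$. Since $n\ge4$, it follows that $a,b\in\langle v\rangle Z(H)$. In particular $a$ and $b$ commute with $y$. So $b^2=1$, and $b=v^lz^k$ with $l,k\in\{0,1\}$.

Now $\alpha(v)=[xa,yb]=vz^l$, so $y=\alpha^2(y)=yz^l$ and $l=0$. Therefore $\alpha$ fixes $a$, and $x=\alpha^2(x)=xa^2$.

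We have shown that $a,b\in H'$. There are 16 pairs $(a,b)\in H'\times H'$, and the 16 inner automorphisms of $H$ give distinct such pairs. Hence $\alpha|_H$ is inner. ∎

## 4. Removing a central factor

**Lemma 4.1.** *Let $G$ be a nonabelian $p$-group, not of type (E1), in which every admissible quadratic automorphism of order $p$ is inner. Put $Z=Z(G)$, $F=\Phi(G)$ and $Z_0=\Omega_1(Z\cap F)$. Then $G=EG_0$, where:*

1. *$[E,G_0]=1$, $E\cap G_0=Z=Z(G_0)$, and $G_0$ is nonabelian;*
2. *$\Phi(G_0)\le F\le Z\Phi(G_0)$;*
3. *the group $K=\{k\in F:[G_0,k]\le Z_0\}$ satisfies $C_{G_0}(K)=ZF$.*

*Proof.* Let $X=\{k\in G:[G,k]\le Z_0\}$. By hypothesis, each homomorphism $G/ZF\to Z_0$ defines an inner automorphism. Thus commutation gives an isomorphism
$$X/Z\cong\operatorname{Hom}(G/ZF,Z_0).$$
Since $Z_0\neq1$, we get $C_G(X)=ZF$.

Suppose first that $|Z_0|>p$. For $D\le Z_0$ of order $p$, put $X_D=\{k:[G,k]\le D\}$. By the isomorphism, these groups generate $X$, and each has centralizer $ZF$. If $D_1\ne D_2$, then $[X_{D_1},X_{D_2}]\le D_1\cap D_2=1$. So every $X_D$ lies in $ZF$, and $X$ is abelian. In this case put $E=Z$.

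Suppose next that $|Z_0|=p$. Commutation is an alternating form on $X/Z$ with radical $Z(X)/Z$. Let $E/Z$ be a complement to the radical.

In both cases $X=E\,Z(X)$ and $Z(E)=Z$. Put $G_0=C_G(E)$. The commutator pairing gives $|G:G_0|=|E:Z|$. Hence $G=EG_0$ and $Z(G_0)=Z$. Also $F=\Phi(E)\Phi(G_0)$ and $\Phi(E)\le Z$, which proves (2).

If $G_0$ were abelian, then $G=E$. This would give $|Z_0|=p$ and $F\le Z$, which is (E1). So (1) holds.

Finally, $K=X\cap F$ and $Z(X)=X\cap ZF=ZK$. Therefore $C_{G_0}(K)=C_{G_0}(X)=ZF$. ∎

An automorphism of $G_0$ centralizing $Z$ and $G_0/F$ extends, by the identity on $E$, to an admissible automorphism of $G$. The extension has the same order. It is noninner, quadratic or cubic whenever the original is.

## 5. The main argument

We will apply the next proposition to $G_0$. Since $F$ can be larger than $\Phi(G_0)$, we allow for this in the statement.

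**Proposition 5.1.** *Let $G$ be a nonabelian $p$-group with centre $Z$, and let $\Phi(G)\le F\le Z\Phi(G)$. Put*
$$Z_1=Z\cap F,\qquad Z_0=\Omega_1(Z_1),\qquad K=\{k\in F:[G,k]\le Z_0\}.$$
*Assume that $C_G(K)=ZF$, and that every quadratic automorphism of order $p$ centralizing $Z$ and $G/F$ is inner. Then $p=2$, $Z_1$ is cyclic, and one of the following holds:*

* *(a) some noninner cubic automorphism of order 2 centralizes $Z$ and $G/F$;*
* *(b) $G=HZ$, where $H\cong H_n$ for some $n\ge4$ and $F=\Phi(H)$.*

The proof occupies the rest of this section. Note that $G/ZF$ is noncyclic, because $G$ is nonabelian.

### Step 1. Counting derivations

Choose $V$ maximal among the elementary abelian normal subgroups of $G$ contained in $F$. Then $V\cap Z=Z_0$. Since $K\le Z(F)$, we can choose a maximal abelian normal subgroup $A$ of $G$ containing $KV$. Then
$$A=C_G(A)\le ZF,\qquad A=(A\cap F)Z,\qquad V=\Omega_1(A\cap F).$$
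Put
$$C=C_G(V),\qquad Y=\{y\in C:[G,y]\le V\},\qquad W=Y\cap A\cap F .$$
Thus $KV\le W$ and $Y\cap A=WZ$.

For $y\in Y$, let $\delta_y(g)=[g,y]$. By hypothesis, every derivation $G/VZ\to V$ defines an inner automorphism. Hence $y\mapsto\delta_y$ induces isomorphisms
$$C_Y(N)/Z\cong\operatorname{Der}(G/N,V)\qquad\text{for all } N\trianglelefteq G \text{ with } VZ\le N\le C.\tag{5.1}$$
In particular $Y/Z$ is elementary abelian, so $y^p\in Z_1$ for all $y\in Y$.

The $p$th power map on the abelian group $W$ has kernel $V$. This gives
$$WZ/VZ\cong W/VZ_1\cong W^p/Z_1^p .\tag{5.2}$$
It also gives $|WZ:Z|=|V|\,|W^p|/|Z_1|$. So (5.1) with $N=A$ yields
$$b_{G/A}(V)=-\log_p|Z_1:W^p|\le0.\tag{5.3}$$

We also need the following fact:
$$\text{if } W^p=Z_1,\text{ then } C_Y(W)=WZ.\tag{5.4}$$
Indeed, an element $y\in C_Y(W)$ centralizes $K$, so it lies in $ZF$. Multiplying by an element of $Z$, we may assume $y\in F$. Choose $w\in W$ with $w^p=y^p$. Then $V\langle yw^{-1}\rangle$ is an elementary abelian normal subgroup of $G$ inside $F$. It equals $V$, so $y\in W$.

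### Step 2. Three configurations

We show that one of the following holds.

* **(I)** $C=A=Y=VZ$, and $V$ is a free $\mathbb F_p[G/VZ]$-module.
* **(II)** $C=A$, $Y=WZ$, $|Y:VZ|=p$, and $b_{G/VZ}(V)=0$.
* **(III)** $A=WZ$, $VZ<A<Y$, the group $C/A$ is cyclic, $Y$ is nonabelian, and $Y/VZ\cong C_p\times C_p$. Moreover, $b_{G/N}(V)=0$ whenever $VZ<N<Y$.

In (II) and (III) we also show that $Z_1=W^p$ is cyclic.

*Suppose first that $Y\le A$.* Then $Y=WZ$, and (5.1) gives $b_{G/VZ}(V)=b_{G/A}(V)$.

If $C=VZ$, then $W=VZ_1$, and (5.3) gives $b_{G/VZ}(V)=-\dim Z_0$. So $H^1(G/VZ,V)=0$, and (I) holds.

If $C>VZ$, Lemma 2.2 shows that $C/VZ$ is cyclic and $b_{G/VZ}(V)=0$. Since $VZ\le Z(C)$, the group $C$ is abelian, so $C=A$. By (5.3), $W^p=Z_1$. By (5.2), $Z_1/Z_1^p\cong Y/VZ$, which is cyclic. Thus $Z_1$ is cyclic and (II) holds.

*Now suppose that there is some $y\in Y\setminus A$.* Apply Lemma 2.2 to $G/A$. It shows that $C/A$ is cyclic and, by (5.3), that $W^p=Z_1$. Hence $J=YA=A\langle y\rangle$ satisfies $|J:A|=p$, and
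$$J/VZ=A/VZ\times\langle yVZ\rangle .$$

Every $G$-homomorphism $A/VZ\to V$ therefore extends to a homomorphism on $J$. By Lemmas 2.2(1) and 2.3, it extends to a derivation on $G$. By (5.1), that derivation is induced by an element of $Y$. Consequently
$$\operatorname{Hom}_G(A/VZ,V)\text{ is one-dimensional, spanned by }\delta_y|_A.\tag{5.5}$$
Here $\delta_y|_A\neq0$ because $C_G(A)=A$.

The nonzero module $A/VZ$ maps equivariantly onto every subgroup of order $p$ in $Z_0$. So (5.5) forces $|Z_0|=p$ and $\delta_y(A)=Z_0$. Thus $Z_1$ is cyclic, and $C_A(y)$ is normal in $G$ and has index $p$ in $A$.

By (5.2), $|WZ:VZ|=p$. By (5.4), $y$ does not centralize $W$. We obtain a decomposition of $G$-modules
$$A/VZ=WZ/VZ\times C_A(y)/VZ .$$
By (5.5) the second factor is trivial. Hence $A=WZ$, and $Y=J$ is nonabelian with $Y/VZ\cong C_p\times C_p$.

If $VZ<N<Y$, then $N$ is abelian and normal in $G$, and $C_Y(N)=N$. Since $|N:Z|=p\,|V:Z_0|=|V|$, formula (5.1) gives $b_{G/N}(V)=0$. So (III) holds.

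### Step 3. Lifting a transvection

Put $V_1=[V,G]$. Then $Z_0\le V_1$. In (I) this follows from freeness. In (II) and (III), $C/A$ is cyclic and $G/A$ is not, so $V_1\ne0$. Hence $V_1$ contains the unique fixed line $Z_0$.

We now choose an abelian normal subgroup $N$ with $VZ\le N\le Y$, and put
$$L=G/N,\qquad U=Y/N\le Z(L).$$
In (I) and (II), take $N=VZ$.

In (III), we choose $VZ<N<Y$ so that *$L$ has a normal subgroup $C_p\times C_p$*. To see that this is possible, write $\bar G=G/VZ$, in which $\bar Y$ is central. If $\bar G$ is abelian, take $N=A$. If $\bar G$ is nonabelian, then $G/N$ is noncyclic for every choice of $N$, and for odd $p$ any choice works. For $p=2$ and $\bar G$ nonabelian, we must avoid quotients of maximal class:

* If $\bar Y\le\bar G'$, then $|L:L'|=|\bar G:\bar G'|$ for any $N$. This exceeds 4, because $\bar G$ has noncyclic centre.
* Otherwise, choose $N$ with $\bar Y\cap\bar G'\le\bar N$. Then the central subgroup $U$ is not contained in $L'$.

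In neither case is $L$ of maximal class.

In all three configurations $L$ is noncyclic, and the following hold.

* **(P1)** Restriction $H^2(L,V)\to H^2(U,V)$ is injective.
* **(P2)** $V$ is free over every subgroup of order $p$ of $L$ not contained in $U$.
* **(P3)** $[N,G]\le V_1$ and $[Y\cap G',G]\le V_1$.

In (I) these are immediate. In (II) they follow from Lemma 2.2; for (P3), apply part (2) to the derivations $\delta_y$ with $y\in Y$.

In (III), Lemma 2.2 likewise gives (P1), (P2) and $[N,G]\le V_1$. If $\bar G$ is nonabelian, the last inclusion holds for every subgroup strictly between $VZ$ and $Y$, so $[Y,G]\le V_1$. If $\bar G$ is abelian, then $G'\le VZ$. Either way (P3) follows.

The group $N/V_1Z$ is a vector space containing a copy of $V/V_1\ne0$. Let $s:N\to Z_0$ be any homomorphism vanishing on $V_1Z$. It is $G$-equivariant by (P3). It extends to a homomorphism on $Y$, because $Y/Z$ is elementary abelian. So (P1) and Lemma 2.3 show that
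$$s\text{ extends to a derivation }\delta:G\to V.\tag{5.6}$$

We have the following test for being noninner:
$$\text{if } |V|\ne4,\text{ no inner automorphism }\alpha\text{ of order }p\text{ has } |[V,\alpha]|=p.\tag{5.7}$$
Indeed, suppose $g$ induces such an $\alpha$. Then $g^p\in Z$ and $g\notin Y$. By (P2),
$$1=\dim V(g-1)=(1-1/p)\dim V,$$
so $p=2$ and $\dim V=2$.

**Claim.** *Either $|V|=4$, or (II) holds and $L$ is a $2$-group of maximal class.*

Suppose not. We first find $x\in G\setminus Y$ with
$$x^p\in N,\qquad [x,G]\le Y .$$
In (I), take $xN$ central of order $p$. In the other cases, $L$ has a normal subgroup $R\cong C_p\times C_p$. We may assume $U\le R$, since otherwise we can replace $R$ by the product of $U$ and a subgroup of order $p$ in $R\cap Z(L)$. Now take $xN\in R\setminus U$.

The map $x-1$ is a $G$-endomorphism of $V$, and $V$ is free over $\langle xN\rangle$ by (P2). We have
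$$C_V(x)\le V_1,\qquad Z_0\le V_1(x-1).\tag{5.8}$$
The first inclusion follows from freeness. For the second, let $M$ be any regular summand of $V$ in (I), and let $M=V$ otherwise. Then $M^G$ is a line. The submodule $M(x-1)$ has dimension $(1-1/p)\dim M\ge2$, so $G$ acts nontrivially on it. Hence $[M,G](x-1)=[M(x-1),G]$ is nonzero and contains $M^G$. This proves (5.8).

If $x^p\in VZ$, then $x^p\in C_V(x)Z\le V_1Z$. So in every case we can choose $s$ as above with
$$s(x^p)=0,\qquad |s(V)|=p .$$
Extend $s$ to $\delta$ by (5.6). Then $\delta(x)(x-1)^{p-1}=\delta(x^p)=0$. By freeness, $\delta(x)=u(x-1)$ for some $u\in V$.

Let $g\in G$ and $j=[x,g]\in Y\cap G'$. By (P3), $\delta(j)(h-1)=\delta([j,h])=0$ for all $h\in G$. Thus $\delta(j)\in Z_0$. Applying $\delta$ to $xg=gxj$ gives
$$\delta(g)(x-1)=\delta(x)(g-1)-\delta(j)=u(g-1)(x-1)-\delta(j).$$
By (5.8), the right side lies in $V_1(x-1)$. So $\delta(g)\in V_1+C_V(x)=V_1$.

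It follows that $\delta\circ\delta=0$. Hence $\alpha_\delta$ is quadratic of order $p$, and it centralizes $Z$ and $G/F$. It is noninner by (5.7). This contradicts the hypothesis and proves the Claim.

If $|V|=4$, then $|G:C|=2$, so $C\ne A$ and (III) holds. Thus in both remaining cases $p=2$ and $Z_1=W^2$ is cyclic. Write $Z_0=\langle z\rangle$.

### Step 4. Case (II), with $L$ of maximal class

Here $N=VZ$, $U=Z(L)$ and $\dim V\ge3$. We prove (a).

Let $aN$ generate a cyclic subgroup of index 2 in $L$, and let $2m$ be its order. Put
$$M=\langle a\rangle VZ,\qquad w=a^m .$$
Then $w\in Y\cap F=W$ and $w\notin VZ$, so $W=\langle w\rangle VZ_1$. Since $W^2=Z_1$, we get
$$Z_1=\langle w^2\rangle,\qquad W=V\langle w\rangle .$$
For every $b\in G\setminus M$, the group $G/Y$ has the presentation $\langle a,b\mid a^m=b^2=(ab)^2=1\rangle$. Also $G=\langle a,b\rangle Z$, because $V\le Z\Phi(G)$.

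*The action of $a$ on $V$.* Let $b\notin M$. We have $w\in Z(M)\setminus Z$. The element $[w,b]\in V$ is therefore nontrivial and centralized by $M$. It is also centralized by $b$, since $b^2\in M$. So $[w,b]=z$.

Similarly, any $v\in C_V(a)\setminus Z_0$ would satisfy $[v,b]=z$. That would give $wv\in Z$, which is false. Hence $C_V(a)=Z_0$, and $a$ acts on $V$ as a single Jordan block. It follows that
$$V_1=V(a-1),\qquad |V:V_1|=2,\qquad 3\le\dim V\le m,\qquad V(a-1)^{m-1}\le Z_0 .$$
In particular $4\mid m$.

*The order of $w$.* Since $aa^b\in Y\cap\Phi(G)\le W$, we can write
$$a^b=a^{-1}w^jv\qquad(v\in V).\tag{5.9}$$
Put $t=v(a-1)^{m-1}\in Z_0$. Taking $m$th powers in (5.9) gives $wz=w^{-1+jm}t$, that is, $w^{2-jm}=zt$. Since $4\mid m$, the left side generates $Z_1\neq1$. Therefore
$$w^2=z,\qquad w^b=w^{-1},\qquad v(a-1)^{m-1}=0.\tag{5.10}$$
This holds for every $b\notin M$.

*The lift vanishes on $w$.* Let $s:N\to Z_0$ have kernel $V_1Z$, and extend it to $\delta$ by (5.6). The map $\chi=s\circ\delta:G\to Z_0$ is a homomorphism. It vanishes on $VZ$ and on $\Phi(G)$, and hence on $Y$.

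Suppose that $\delta(w)=\delta(a)(a-1)^{m-1}$ is nonzero. Then $\delta(w)=z$, $\dim V=m$ and $\chi(a)\ne0$. Replacing $b$ by $ab$ if necessary, we may assume $\chi(b)\neq0$. Thus $u=\delta(b)\notin V_1$. Note that $b^2\in Y$ and $\delta(b^2)=u(b-1)$.

If $b^2\in VZ$, then (P2) gives $C_V(b)\le V_1$. So $b^2\in V_1Z$ and $\delta(b^2)=0$. But then $u\in C_V(b)\le V_1$, a contradiction.

Hence $b^2\in wv'Z$ for some $v'\in V$. Since $b$ commutes with $b^2$, we have $v'(b-1)=z$. There are two possibilities.

* Suppose $v'\notin V_1$. Then $\delta(b^2)=z+z=0$, so $b$ fixes $u$. The vectors $ua^i$, for $i$ modulo $m$, form a basis of $V$, and $b$ sends $ua^i$ to $ua^{-i}$. Every vector in $V(b-1)$ therefore has coefficient 0 at $u$. But $z=\sum_i ua^i$ lies in $V(b-1)$, a contradiction.

* Suppose $v'\in V_1$. Since $\dim V=m$, (5.10) shows that the element $v$ in (5.9) also lies in $V_1$. Modulo $V_1Z$ we then have $a^b,b^2\in\langle a\rangle$ and $a^{2m}=1$. So $|G:V_1Z|\le4m$. But $|G:V_1Z|=2|L|=8m$, a contradiction.

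Thus $\delta(w)=0$.

*Correcting the lift.* The element $a$ centralizes $\langle w\rangle\cong C_4$, the element $b$ inverts it, and $4\mid m$. So in $(G/Y)\ltimes\langle w\rangle$, any pair $aw^i,bw^k$ satisfies the defining relations of $G/Y$. Hence there is a derivation $\varepsilon:G/Y\to\langle w\rangle$ with any prescribed values at $a$ and $b$. Choose these values so that the homomorphism $g\mapsto\varepsilon(g)^2$ equals $\chi$.

In multiplicative notation, define a derivation $\gamma:G\to W$ by $\gamma(g)=\delta(g)\varepsilon(g)$. It vanishes on $Z$ and on $w$, and it agrees with $s$ on $V$. Therefore
$$\gamma(g)^2=\chi(g),\qquad\gamma(\gamma(g))=\chi(g).$$
By (2.1), $\alpha=\alpha_\gamma$ satisfies $\alpha^2=1$. It centralizes $Z$ and $G/F$. It is cubic because $[G,\alpha,\alpha]\le Z_0$. Finally $[V,\alpha]=Z_0$, so $\alpha$ has order 2 and is noninner by (5.7). This proves (a).

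### Step 5. Case (III), with $|V|=4$

Here $|G:C|=2$ and $|W:Z_1|=4$. The noncyclic group $G/ZF=G/C_G(K)$ embeds in $\operatorname{Hom}(K/Z_1,Z_0)$, and $K\le W$. Hence $K=W$ and $|G:ZF|=4$.

Take $y\in Y\setminus A$. It does not centralize $W=K$, so $y\notin ZF$. Thus $ZF/A$ is a subgroup of the cyclic group $C/A$ that does not contain the involution $yA$. It follows that
$$A=ZF,\qquad F=W,\qquad C=Y .$$

Choose $x\notin C$, and put $H=\langle x,y\rangle$, $w=x^2$ and $v=[x,y]\in V$. Then $G=HZ$ and $G'\le V$. The abelian group $G/VZ_1$ is generated by $x$ and elements of order at most 2. Hence
$$W=F=\Phi(G)Z_1=\langle w\rangle VZ_1 .$$
Since $W^2=Z_1$, we obtain $Z_1=\langle x^4\rangle$. Since $y$ does not centralize $W$, we have $1\ne[w,y]=v^xv$. Thus $V=\langle v,z\rangle$ and $[v,x]=[w,y]=z$.

Let $x$ have order $2^n$, so $n\ge3$. Then $F=\langle x^2,v\rangle=\Phi(H)$ has order $2^n$, and $|H|=2^{n+2}$. For some $i$ we have
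$$x^{2^n}=v^2=[v,y]=[x^4,y]=1,\qquad [v,x]=x^{2^{n-1}},\qquad y^2=x^{4i}.$$
These relations allow order at most $2^{n+2}$, so they define $H$. Since $|G:Z|=16$, we also have $H\cap Z=\langle x^4\rangle$.

*Suppose $n=3$.* We have $[x^{-1},y]=vz$, so $x\mapsto x^{-1}$, $y\mapsto y$ preserves the relations. This automorphism of $H$ has order 2 and fixes $x^4$. Extend it by the identity on $Z$ to an automorphism $\alpha$ of $G$. Then $[G,\alpha]\le F$ and $[F,\alpha]\le\langle z\rangle$, so $\alpha$ is cubic. It is noninner because $x^{-2}\notin V$ and $G'\le V$. Thus (a) holds.

*Suppose $n\ge4$.* We have
$$(yw^k)^2=x^{4(i+k(1+2^{n-3}))}.$$
Since $1+2^{n-3}$ is odd, this is trivial for some $k$. Replacing $y$ by $yw^k$ changes neither $v$ nor the other relations. So $H\cong H_n$, and (b) holds.

This completes the proof of Proposition 5.1. ∎

## 6. Proofs of Theorem A and its corollaries

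Throughout this section, $Z=Z(G)$ and $\Phi=\Phi(G)$.

**Proof of Theorem A.** Proposition 3.2 shows that groups of type (E1) or (E2) have no automorphism of the required kind.

Let $G$ be of neither type. If $G$ has a noninner admissible quadratic automorphism of order $p$, we are done. Otherwise write $G=EG_0$ as in Lemma 4.1. By that lemma and the remark after it, Proposition 5.1 applies to $G_0$ with $F=\Phi$. So $p=2$ and $Z\cap\Phi$ is cyclic.

Conclusion (b) would give $G=HE$ with $[H,E]=1$ and $\Phi=\Phi(H)$, which is (E2). Hence (a) holds. The automorphism it provides extends to a noninner admissible cubic involution of $G$. ∎

**Proof of Corollary B.** Suppose first that $Z$ is noncyclic. If $Z\cap\Phi$ is noncyclic, then $G$ is of neither exceptional type, and Theorem A applies. Otherwise there is $c\in Z\setminus\Phi$ of order $p$. Take a nontrivial homomorphism $f:G/Z\Phi\to\langle c\rangle$. Then $g\mapsto gf(g)$ is a quadratic automorphism of order $p$ fixing $Z$. It is noninner because it acts nontrivially on $G/\Phi$.

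Now let $Z$ be cyclic. By Theorem A, only the exceptional types remain.

*Type (E2).* In $H$ we have $(xy)^4=x^4$, $[xy,y]=v$ and $[v,xy]=z$. So $x\mapsto xy$, $y\mapsto y$ defines an involutory automorphism of $H$ fixing $Z(H)$. Extend it by the identity on $C_G(H)$. The extension fixes $Z$ and acts nontrivially on $G/\Phi$. It is quadratic, since it centralizes both $\langle y,v,z\rangle$ and the quotient by this subgroup.

*Type (E1).* Here $G/Z$ is elementary abelian and $|G'|=p$. Let $P$ be generated by $Z$ and two noncommuting elements. Then $|P:Z|=p^2$, $Z(P)=Z$ and $|G:C_G(P)|\le p^2$, so $G=PC_G(P)$. It suffices to find a suitable automorphism of $P$ that fixes $Z$ and acts nontrivially on $P/Z$. Its extension by the identity on $C_G(P)$ is then noninner.

If $p$ is odd, the $p$th power map $P\to Z$ is a homomorphism whose kernel has order at least $p^2$. So we can write $P=\langle x,y\rangle Z$ with $y^p=1$. The map $x\mapsto xy$, $y\mapsto y$, together with the identity on $Z$, is a quadratic automorphism of order $p$.

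If $p=2$, then $|Z:Z^2|=2$. So two of the three nontrivial cosets of $Z$ in $P$ have the same square modulo $Z^2$. Hence we can write $P=\langle x,y\rangle Z$ with $x^2=y^2$. Interchanging $x$ and $y$ and fixing $Z$ gives an involution $\alpha$. It is cubic because $[P,\alpha,\alpha]\le Z$. ∎

**Proof of Corollary C.** We first construct the automorphism when $G$ is not one of the listed groups.

If $Z\not\le\Phi$, take a homomorphism $f:G\to\Omega_1(Z\cap\Phi)$ that is nontrivial on $Z$. Then $g\mapsto gf(g)$ works. So assume $Z\le\Phi$. By Theorem A we may assume that $G$ has type (E1) or (E2). Since $G$ is not listed, $p=2$ and $Z$ is cyclic of order at least 4.

Put $D=G$ in type (E1), and $D=C_G(H)$ in type (E2). Then $\Phi(D)\le Z$. Generate $D$ by a generator of $Z$ and lifts $d_i$ of a basis of $D/Z$. Defining relations specify the order and centrality of $Z$, the squares $d_i^2\in Z$, and the commutators $[d_i,d_j]\in\Omega_1(Z)$. Inverting all the generators preserves these relations. This gives an involution of $D$ that inverts $Z$ and centralizes $D/Z$.

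In type (E2), combine it with the automorphism $x\mapsto x^{-1}$, $y\mapsto y$ of $H$, which also inverts $H\cap D=Z$. In both types, the resulting involution of $G$ centralizes $G/\Phi$. It is noninner because it acts nontrivially on $Z$.

Conversely, let $G$ be one of the listed groups, so that it has type (E1) with $Z=\Phi$. Let $\alpha$ have order $p$ and centralize $G/\Phi$. By Proposition 3.2, it suffices to show that $\alpha$ centralizes $Z$.

This is clear if $|Z|=2$, so let $p$ be odd. Write $\alpha(g)=gf(g)$ with $f\in\operatorname{Hom}(G,Z)$. Since $f(Z)=f(\Phi)\le Z^p$, the automorphism $\alpha$ acts on $Z$ as a power $\mu\equiv1\pmod p$. Then
$$\alpha^p(g)=g\,f(g)^{1+\mu+\dots+\mu^{p-1}},$$
and the exponent is congruent to $p$ modulo $p^2$. So $f(G)$ has exponent $p$, and $f$ vanishes on $\Phi=Z$. ∎

## 7. Proof of Theorem D

Let $x_1,\dots,x_d$ be a minimal generating set of $P$, so $d\ge2$. Let $m$ be the order of $x_2$, and let $\langle t\rangle$ be cyclic of order $p^2m$. In $P\times\langle t\rangle$ put
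$$q_2=(x_2,t),\qquad q_i=(x_i,1)\quad(i\ne2),\qquad Q=\langle q_1,\dots,q_d\rangle .$$
The kernel $R$ of the projection $Q\to P$ contains $c=q_2^m$, which is central of order $p^2$.

Let $B=\mathbb F_pQ$ be the regular module, and let $e\in B$ be the basis vector corresponding to $1\in Q$. Define
$$G=\langle q_1e,\ q_2,\dots,q_d\rangle\le Q\ltimes B .$$
The group $G$ maps onto $Q$. Let $N$ be the preimage of $R$ in $G$, so that $G/N\cong P$. Since $G$ is generated by $d$ elements and $P$ needs $d$ generators, $N\le\Phi(G)$.

The subgroup $G\cap B\le N$ is a $Q$-submodule of $B$. Since $c\in G$, it contains $[q_1e,c]=e(c-1)$. It therefore contains $I=B(c-1)$, and
$$\dim I=(1-p^{-2})|Q|>|Q|/p .$$
A nonidentity element of $Q$ fixes a subspace of $B$ of dimension at most $|Q|/p$. So $Q$ acts faithfully on $I$, and $C_G(N)\le G\cap B$.

On the other hand,
$$C_B(R)\le C_B(c)=B(c-1)^{p^2-1}\le I\le N .$$
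Consequently
$$C_G(N)=Z(N)=C_B(R)\cong\mathbb F_p[Q/R]\cong\mathbb F_pP .$$

Finally, let $\alpha$ be an automorphism of $G$ fixing $N$ elementwise. Then $g^{-1}\alpha(g)\in C_G(N)$ for all $g\in G$. So $gN\mapsto g^{-1}\alpha(g)$ is a derivation from $P$ to $\mathbb F_pP$. Every such derivation is principal, and hence $\alpha$ is inner. ∎

When $P$ is elementary abelian, this construction gives a metabelian group $G$ with $N=\Phi(G)$.
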